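# p-adic representations and universal norms

Claude

*Autonomous unpublished manuscript*

**Perfectoid towers of varieties**

**Résumé.** On détermine les normes universelles de Bloch–Kato dans la cohomologie médiane d'une tour perfectoïde de variétés, à coefficients dans un système local de de Rham géométriquement semi-simple.

**Abstract.** Let $U$ be a smooth variety of dimension $d$ over a finite extension $K$ of $\mathbb Q_p$. Let $(U_n)$ be a perfectoid tower of étale covers, for instance a Kummer tower or a tower of Shimura varieties of Hodge type. Let $\mathbb L$ be a geometrically semisimple de Rham local system, and $\mathrm{Fil}^1\mathbb L$ its largest sub-local system with strictly positive Hodge–Tate weights. We prove that, up to a module of invariants, the projective limit of the groups $H^1_g(K(\mu_{p^m}),H^d(U_{n,\bar K},\mathbb L(d)))$ is the projective limit of the full groups $H^1$ attached to $\mathrm{Fil}^1\mathbb L$. For $d=0$ this is Nekovář's conjecture, proved by Perrin-Riou and Berger.

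---

Let $p$ be a prime, $K$ a finite extension of $\mathbb Q_p$, and $C$ the completion of $\bar K$. Put $K_m=K(\mu_{p^m})$ and $K_\infty=\bigcup K_m$. An elliptic curve with good reduction over $K$ has many norm-compatible systems of points along $K_\infty$ if the reduction is ordinary [Ma]. If the reduction is supersingular, the pro-$p$ part of the group of such systems is zero. Nekovář proposed to explain this dichotomy by Hodge–Tate weights.

We give the cyclotomic character $\chi$ the weight $1$. Let $T$ be a finitely generated $\mathbb Z_p$-module with a continuous action of $G_K$, such that $V=\mathbb Q_p\otimes T$ is de Rham. Let $\mathrm{Fil}^jV$ be the largest subrepresentation with weights $\ge j$. It is the intersection of $V$ with the part of $C\otimes V$ of weights $\ge j$. Let $\mathrm{Fil}^jT$ be its inverse image in $T$, and let $H^1_g(K',T)$ be the inverse image of the Bloch–Kato subspace $H^1_g(K',V)$. For an algebraic extension $L/K$, put
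$$Z^1(L,T)=\varprojlim H^1(K',T),\qquad Z_g(L,T)=\varprojlim H^1_g(K',T),$$
the limits being taken over finite subextensions, for corestriction. Recall that $L$ is *deeply ramified* if its completion is perfectoid.

**0.1. Theorem.** *1) There is an exact sequence*
$$0\to Z^1(K_\infty,\mathrm{Fil}^1T)\to Z_g(K_\infty,T)\to (T/\mathrm{Fil}^1T)^{G_{K_\infty}}.$$

*2) If the weights of $V$ are $\ge0$ and $L$ is deeply ramified, then $Z_g(L,T)=Z^1(L,\mathrm{Fil}^1T)$.*

Part 1 is Nekovář's conjecture. Perrin-Riou [PR] proved it for $V$ crystalline and $K$ unramified, and Berger [Be] proved it in general. Part 2 is due to Coates and Greenberg [CG] for abelian varieties and to Ponsinet [P1] in general; see [P2] for further cases.

In these results the field grows and the representation stays fixed. Heegner points, special cycles and Beilinson–Kato elements, however, live in towers of *varieties*. Kato's elements are compatible with traces at full level, whereas the constructions of compatible Heegner classes use an ordinary projector. It is natural to ask what replaces Theorem 0.1 when the variety grows too.

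Let $U$ be a smooth connected quasi-projective $K$-variety of dimension $d\ge1$, and let $\cdots\to U_1\to U_0=U$ be finite étale covers. Let $\mathbb L$ be a de Rham local system of free $\mathbb Z_p$-modules on $U$. Using trace maps, put
$$T_n(\mathbb L)=H^d(U_{n,\bar K},\mathbb L(d)),\qquad \mathbb H(\mathbb L)=\varprojlim_n T_n(\mathbb L),$$
$$Z^1(L,\mathbb L)=\varprojlim_n Z^1(L,T_n(\mathbb L)),\qquad Z_g(L,\mathbb L)=\varprojlim_n Z_g(L,T_n(\mathbb L)).$$
Theorem 0.1 expresses $Z_g$ through the modules $\mathrm{Fil}^1T_n(\mathbb L)$. These depend on the reduction of every $U_n$ and are unknown in general. For projective curves and $\mathbb L=\mathbb Z_p$, for example, they are the multiplicative parts of the Tate modules of the Jacobians. We show that their limit depends only on $\mathrm{Fil}^1\mathbb L$. Here $\mathrm{Fil}^j\mathbb L$ is the largest sub-local system whose stalks at closed points have weights $\geq j$.

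Fix a normal projective compactification $X$ of $U$, and let $X_n$ be its normalisation in $U_n$. We view $X_{n,C}$ as an adic space and put $X_\infty=\varprojlim X_{n,C}$, a limit of diamonds. We write $X^B$ for the Berkovich space of $X_C$. For an affinoid $P\subset X_C$, we write $P^\circ$ for its interior in $X^B$ and $P_\infty$ for its inverse image in $X_\infty$.

**Definition.** An affinoid $P$ is *small* if $P_\infty$ is affinoid perfectoid. The tower is *perfectoid* if the interiors of the small affinoids cover $X^B$, possibly after finitely many initial terms have been removed.

Two families of examples are checked in 2.2.

* *Kummer towers.* The variety $U$ has a quasi-finite map to $\mathbb G_m^r$, and $U_n$ is obtained by extracting $p^n$-th roots of the coordinates. Every smooth variety is covered by such open sets.
* *Level towers.* The variety $U$ has a quasi-finite map to a Siegel modular variety, and $U_n$ is obtained by adding full level $p^n$. The towers of Shimura varieties of Hodge type, compact or not, are also perfectoid.

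**In statements 0.2 to 0.7 the tower is perfectoid, and $\mathbb Q_p\otimes\mathbb L$ is semisimple on $U_{\bar K}$.** The latter holds for representations of $G_K$, for irreducible local systems, and for the cohomology of smooth projective families.

**0.2. Theorem.** *1) There is an exact sequence*
$$0\to Z^1(K_\infty,\mathrm{Fil}^1\mathbb L)\to Z_g(K_\infty,\mathbb L)\to \mathbb H(\mathbb L/\mathrm{Fil}^1\mathbb L)^{G_{K_\infty}}.$$

*2) If the weights of $\mathbb L$ are $\ge0$ and $L$ is deeply ramified, then $Z_g(L,\mathbb L)=Z^1(L,\mathrm{Fil}^1\mathbb L)$.*

There is no hypothesis on $K$ or on the reduction of the $U_n$. We deduce the theorem from the following statement.

**0.3. Theorem.** *For every integer $j$, we have $\varprojlim_n\mathrm{Fil}^jT_n(\mathbb L)=\mathbb H(\mathrm{Fil}^j\mathbb L)$.*

**Definition.** Following [PR], we say that $\mathbb L$ satisfies (N) if $\mathrm{Fil}^1\mathbb L=0$.

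An irreducible local system satisfies (N) as soon as one of its weights is $\le0$. Its stalks need not satisfy (N).

**0.4. Corollary.** *If $\mathbb L$ satisfies (N), every component of an element of $Z_g(K_\infty,\mathbb L)$ is a torsion class in $H^1(K_m,T_n(\mathbb L))$.*

For example, let $d=2c-1$. Any family of homologically trivial cycles of codimension $c$ on the $U_{n,K_m}$, compatible with push-forward, has torsion $p$-adic Abel–Jacobi images. This is the case $\mathbb L=\mathbb Z_p(1-c)$. Kato's elements correspond to $\mathbb L=\mathbb Z_p(1)$, for which $Z_g=Z^1$.

**0.5. Corollary.** *Suppose that $U$ is projective, that the tower is a torsor under a uniform pro-$p$ group $G$, and that $\mu_{2p}\subset K$. Let $e$ be the Euler characteristic of $U_{\bar K}$. Then $Z_g(K_\infty,\mathbb L)$ has rank*
$$(-1)^d\,e\,[K:\mathbb Q_p]\,\operatorname{rk}\mathrm{Fil}^1\mathbb L$$
*over $\mathbb Z_p[[G\times\mathrm{Gal}(K_\infty/K)]]$.*

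**0.6. Corollary.** *Let $d=1$, let $J_n$ be the Jacobian of $X_n$, and let $L$ be deeply ramified. Then*
$$\varprojlim_{n,\ K'\subset L}J_n(K')^{\wedge p}=0,\qquad \varinjlim_nH^1(L,J_n)[p^\infty]=0 .$$

Thus the Jacobians of a perfectoid tower behave in the limit like a supersingular elliptic curve, whatever their reduction. In particular, for the Fermat curves of degree $p^n$ or the modular curves of full level $Np^n$, the limit of the $p$-primary Selmer groups over a cyclotomic $\mathbb Z_p$-extension has no local condition at $p$.

The main new ingredient is a unique continuation theorem. Put $\tilde H^i_c(\cdot)=\varinjlim H^i_c(U_{n,\bar K},\cdot)$. The meaning of "supported" is given in 2.3.

**0.7. Theorem.** *Suppose $U$ geometrically connected. Let $B$ be a non-empty open subset of the adic space $U_C$, and let $M$ be a finite quotient of $\tilde H^d_c(\mathbb Z/p^k)$. Then the classes of $\tilde H^d_c(\mathbb Z/p^k)\otimes\mathcal O_C$ supported above $B$ map almost onto $M\otimes\mathcal O_C$.*

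**Remarks.** 1) Semisimplicity cannot be dropped from 0.2 and 0.3. Take the Kummer tower of $\mathbb G_m$, and let $\mathbb L$ be the Kummer extension of $\mathbb Z_p(-1)$ by $\mathbb Z_p$. It satisfies (N). However $T_n(\mathbb L)=\mathbb Z/p^n\oplus\mathbb Z_p(-1)$, and the torsion subgroups have limit $\mathbb Z_p$.

2) Theorem 0.1 is an input to the proof. The restriction on weights in 0.2(2) is inherited from it, and we do not remove it. Our results are local, and we claim no bound on global Selmer ranks.

Here is the idea of the proof. An element $y$ of $\mathbb H(\mathbb L)$ is a linear form on $\tilde H_c^d(\mathbb L^\vee)$. If it avoids the lowest weight, it kills the classes built from the corresponding Hodge–Tate sub-bundle. Modulo $p^k$, this sub-bundle is constant on a small ball. By Theorem 0.7 the ball sees all the cohomology, with no loss of a power of $p$ however small the ball is. So $y$ satisfies globally the linear condition imposed by each stalk, and these conditions together define a sub-local system.

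Theorem 0.7 is modelled on Malgrange's vanishing of top coherent cohomology on a non-compact connected complex manifold. We run a Runge argument on the tilt, then remove the denominators with Frobenius, as in the proof of the primitive comparison theorem [S2]. The cohomological framework is that of [S4] and [HJ].

Section 1 deduces the other statements from Theorem 0.3. Section 2 sets up the tools. Section 3 proves unique continuation on a curve. Section 4 proves it in general and finishes the proofs of 0.7 and 0.3.

## 1. Classical Iwasawa theory

**1.1. The form of Theorem 0.1.** The references do not allow torsion in $T$, so we explain the passage to our statement. The module $T''=T/\mathrm{Fil}^1T$ is free and $\mathrm{Fil}^1T''=0$. For $L$ deeply ramified we have $\varprojlim H^0(K',T'')=0$, which gives an exact sequence
$$0\to Z^1(L,\mathrm{Fil}^1T)\to Z^1(L,T)\to Z^1(L,T'').$$
The first term lies in $Z_g(L,T)$, since $H^1_g=H^1$ in strictly positive weights.

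By [Be], $Z_g(K_\infty,T'')$ is a torsion Iwasawa module. It therefore lies in $T''^{G_{K_\infty}}$, embedded by inflation [PR, 1.1]. If the weights are $\ge0$, then [P1, Theorem 1] gives $H^1_e(L,A)=H^1(L,A)$ for $A=\mathrm{Hom}(T'',\mu_{p^\infty})$. By local duality this means $Z_g(L,T'')=0$.

**1.2. Theorem 0.3 implies Theorem 0.2.** Apply 0.1 to $T_n=T_n(\mathbb L)$ and pass to the limit. The cohomology of $G_{K'}$ commutes with these projective limits of compact modules. Hence 0.3 gives
$$\varprojlim Z^1(L,\mathrm{Fil}^1T_n)=Z^1(L,\mathrm{Fil}^1\mathbb L).$$
It also gives $\varprojlim T_n/\mathrm{Fil}^1T_n=\mathbb H(\mathbb L)/\mathbb H(\mathrm{Fil}^1\mathbb L)$. This quotient embeds in $\mathbb H(\mathbb L/\mathrm{Fil}^1\mathbb L)$ because $\mathbb H$ is left exact (2.3.1).

**1.3. Proof of 0.4.** By 1.1 and 1.2, an element of $Z_g(K_\infty,\mathbb L)$ is inflated from $\mathbb H(\mathbb L)^{G_{K_\infty}}$. Fix $n$ and put $V_n=\mathbb Q_p\otimes T_n$. Since $V_n$ is Hodge–Tate, for large $m$ the group $\mathrm{Gal}(K_\infty/K_m)$ acts on $V_n^{G_{K_\infty}}$ by a sum of powers of $\chi$. Only the trivial character has cohomology. The component in $H^1(K_m,V_n)$ is therefore $v\otimes\log\chi$ with $v\in V_n^{G_{K_m}}$. It dies in $H^1(K_m,B_{\rm dR}\otimes V_n)$ only if $v=0$. Small values of $m$ follow by corestriction.

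**1.4. Proof of 0.5.** Put $\Gamma=\mathrm{Gal}(K_\infty/K)$ and $\Lambda=\mathbb Z_p[[G\times\Gamma]]$. For any local system $\mathbb L$, the modules $\mathbb H^i=\varprojlim H^i(U_{n,\bar K},\mathbb L(d))$ are the cohomology of a perfect complex over $\mathbb Z_p[[G]]$. They vanish for $i<d$ by 2.3.1. The same holds for $\mathbb L^\vee$, so Poincaré duality shows that they are torsion for $i>d$.

The limit of the $R\Gamma(U_{n,K_m},\mathbb L(d))$ is perfect over $\Lambda$. By Tate's formula its Euler characteristic is $-[K:\mathbb Q_p]\,e\operatorname{rk}\mathbb L$. Consider the terms $\varprojlim_m H^j(K_m,\mathbb H^i)$ of the Hochschild–Serre spectral sequence.

* For $j=0$ they vanish.
* For $j=2$ they are finitely generated over $\mathbb Z_p[[G]]$ by local duality, hence $\Lambda$-torsion.
* For $j=1$ they are subquotients of a finite power of $\mathbb H^i\hat\otimes\mathbb Z_p[[\Gamma]]$, because $G_K$ is topologically finitely generated. So they are torsion unless $i=d$.

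Thus $Z^1(K_\infty,\mathbb L)$ has rank $(-1)^de\,[K:\mathbb Q_p]\operatorname{rk}\mathbb L$. Apply this to $\mathrm{Fil}^1\mathbb L$. The last term in 0.2(1) is finitely generated over $\mathbb Z_p[[G]]$, hence $\Lambda$-torsion.

**1.5. Proof of 0.6.** The Kummer map embeds $J_n(K')^{\wedge p}$ in $H^1_g(K',T_pJ_n)$. By 0.1(2), the first limit embeds in $\varprojlim_n Z^1(L,\mathrm{Fil}^1T_pJ_n)$. Now $T_pJ_n\subset T_n(\mathbb Z_p)$, so $\varprojlim\mathrm{Fil}^1T_pJ_n=0$ by 0.3. The second equality follows from the first by Tate duality.

## 2. Preliminaries

### 2.1. De Rham local systems

We use the following results.

By [LZ, Theorems 1.5 and 3.9], a local system on $U$ is de Rham as soon as its stalk at one closed point is de Rham. The filtered bundle with connection $D_{\rm dR}(\mathbb L)$ is then compatible with pull-back, and its graded pieces are vector bundles. In particular the weights are constant on $U$, and subquotients of de Rham local systems are de Rham.

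By [DLLZ, Theorem 1.1], $\mathbb Q_p\otimes T_n(\mathbb L)$ is de Rham. Its filtered module is computed by the logarithmic de Rham complex of $D_{\rm dR}(\mathbb L(d))$, which lies in degrees $0,\dots,d$. Hence, if $\mathbb L$ has weights $\ge j$, so does $T_n(\mathbb L)$.

Suppose $U$ geometrically connected. Choose $x_0\in U(\bar K)$ and put $T=\mathbb L_{x_0}$. Then
$$(\mathrm{Fil}^j\mathbb L)_{x_0}=\bigcap_{x,\gamma}\gamma^{-1}(\mathrm{Fil}^j\mathbb L_x),\tag{1}$$
where $x$ runs over $U(\bar K)$ and $\gamma$ over the étale paths from $x_0$ to $x$ in $U_{\bar K}$. Indeed, $\pi_1(U,x_0)$ permutes the submodules on the right. Their intersection therefore defines a sub-local system, which is clearly the largest one with weights $\ge j$.

Formula (1) shows that $\mathrm{Fil}^j\mathbb L$ is saturated. It also shows that its formation commutes with finite extensions of $K$ and with finite étale pull-back. So in proving 0.3 and 0.7 we may enlarge $K$, remove initial terms of the tower, and treat components separately. (In 0.7, the inverse image of $B$ meets every geometric component of every $U_n$. After removing terms, the statements for the components together give the original statement.)

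**From now on $U$ is geometrically connected, and the interiors of the small affinoids cover $X^B$.**

**2.1.1. Lemma.** *Let $w$ be the lowest weight of $\mathbb L$, let $x\in U(K')$, and let $\phi:\mathbb L_x\to C(w)$ be $G_{K'}$-equivariant. After multiplication by a power of $p$, $\phi$ extends to a morphism of pro-étale sheaves $\tilde\phi:\mathbb L\to\hat{\mathcal O}^+(w)$ on an affinoid neighbourhood of $x$ over $K'$.*

*Proof.* Put $\mathcal D=D_{\rm dR}(\mathbb L^\vee)$, so that $\mathrm{Fil}^w\mathcal D=\mathcal D$. The comparison isomorphism gives
$$\mathbb L^\vee\otimes\mathrm{gr}^w\mathcal O\mathbb B_{\rm dR}=\bigoplus_i\mathrm{gr}^i\mathcal D\otimes\mathrm{gr}^{w-i}\mathcal O\mathbb B_{\rm dR}.$$
The graded connection kills $\mathrm{gr}^w\mathcal D\otimes1$, because $\mathrm{gr}^{w-1}\mathcal D=0$. By the graded Poincaré lemma [S2, §6], this subsheaf lies in $\mathbb L^\vee\otimes\hat{\mathcal O}(w)$. The fibre of the vector bundle $\mathrm{gr}^w\mathcal D$ at $x$ is $(\mathbb L_x^\vee\otimes C(w))^{G_{K'}}$. Extend $\phi$ to a section of it on an affinoid. This section is bounded by quasi-compactness. □

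### 2.2. Perfectoid towers

Rational subsets of small affinoids are small.

Suppose that $X'_n\to X_n$ are compatible finite morphisms of towers, and that $P$ is small with $P_\infty=\mathrm{Spa}(R,R^+)$. Each $X'_{n,C}\times_{X_{n,C}}P_\infty$ is represented by the perfectoidisation of a finite $R$-algebra [BS, Theorem 10.11]. It is affinoid perfectoid, and so is the limit over $n$. Hence *a tower finite over a perfectoid tower is perfectoid*. This argument is taken from [HJ]. It applies in particular to the pull-back of our tower to a finite étale cover of $U$.

This reduces the examples of the introduction to two cases. The first is $\mathbb P^r$ with the $p$-th power maps. The polydiscs of radius $|p|^{-1}$ in the standard charts are small, and their interiors cover.

The second is the tower of Satake compactifications of Siegel varieties. By [S4, Theorem 3.3.18], the flag variety is covered by finitely many unit polydiscs in big cells, whose inverse images under the Hodge–Tate period map are affinoid perfectoid and come from affinoids at finite level. Translation by an element of $\mathrm{GSp}_{2g}(\mathbb Q_p)$ gives the same for the concentric polydiscs of radius $|p|^{-1}$. At a large enough level, the interiors of the latter affinoids contain the former ones, and so they cover.

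### 2.3. Cohomology

The word "almost" refers to the maximal ideal of $\mathcal O_C$. Let $j$ denote the open immersions of $U_n$ in $X_n$ and their limit. On the topological space $|X_\infty|$, put $\mathcal I_k=j_!(\mathcal O^+/p^k)$. We use four standard facts; compare [S4, §4.2] and [HJ].

**(a)** The space $|X_\infty|$ is spectral of dimension $\le d$. Its cohomological dimension is therefore $\le d$ [Sd]. So $H^d(X_\infty,\cdot)$ is right exact and commutes with direct sums.

**(b)** Let $P$ be small, with $P_\infty=\mathrm{Spa}(R,R^+)$. The boundary in $P_\infty$ is an affinoid perfectoid $\mathrm{Spa}(S,S^+)$. The maps $R^+\to S^+$ and $R^{\flat+}\to S^{\flat+}$ are almost surjective [BS, Theorem 7.4 and Remark 7.5]. Put
$$I(P)=\ker(R^\flat\to S^\flat),\qquad I^+(P)=I(P)\cap R^{\flat+}.$$
By almost acyclicity of $\mathcal O^+$, the higher analytic and étale cohomology of $\mathcal I_k$ on $P_\infty$ is almost zero. Moreover $I^+(P)\to H^0(P_\infty,\mathcal I_1)$ is almost surjective.

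**(c)** For a local system $\mathbb M$ on $U$ killed by $p^k$, the natural map
$$H^i_c(U_{n,\bar K},\mathbb M)\otimes\mathcal O_C\to H^i_{\text{ét}}(X_{n,C},j_!\mathbb M\otimes\mathcal O^+/p^k)$$
is an almost isomorphism [S3, Theorem 3.13].

**(d)** Passing to the limit in (c) and using (b), we get an almost isomorphism between $\tilde H^i_c(\mathbb Z/p^k)\otimes\mathcal O_C$ and $H^i(X_\infty,\mathcal I_k)$. For $k=1$ it commutes with Frobenius.

For an open set $B\subset X_C$, let $\mathcal I_{k,B}$ be the extension by zero of the restriction of $\mathcal I_k$ to $B_\infty$. The classes *supported above $B$* are those that come from $H^d(X_\infty,\mathcal I_{k,B})$ through (d).

**2.3.1. Lemma.** *For every finite $p$-primary local system $\mathbb M$, we have $\tilde H^i_c(\mathbb M)=0$ for $i>d$. Consequently $\tilde H^d_c$ is right exact. On finite $p$-primary or $\mathbb Z_p$-local systems, $\varprojlim H^i(U_{n,\bar K},\cdot)$ vanishes for $i<d$, and $\mathbb H$ is left exact.*

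*Proof.* For $\mathbb Z/p^k$ this follows from (a) and (d). By 2.2 it holds for $\rho_*(\mathbb Z/p^k)$ when $\rho$ is finite étale. Every $\mathbb M$ is a quotient of a finite sum of such sheaves. The vanishing follows by descending induction on $i$, starting above $2d$. The last assertions follow by Poincaré duality. □

### 2.4. A density lemma

Fix $\varpi\in\mathcal O_C$ with $\varpi^2=p$. An almost morphism to $\mathcal O_C/p$ induces a true morphism to $\mathcal O_C/\varpi$. The latter module has no non-zero almost zero element, and $\varprojlim_{x\mapsto x^p}\mathcal O_C/\varpi=\mathcal O_{C^\flat}$.

Let $\psi:\tilde H^d_c(\mathbb F_p)\to\mathbb F_p$ be a linear form. By (d) it gives an $\mathcal O_C$-linear map commuting with Frobenius,
$$\lambda:H^d(X_\infty,\mathcal I_1)\to\mathcal O_C/\varpi.$$
Call an open set $B\subset X_C$ *null* if $\lambda$ kills the image of $H^d(X_\infty,\mathcal I_{1,B})$. By (a), a union of null open sets is null. Let $\mathcal N$ be the largest null open set. If $\mathcal N=X_C$, then $\psi=0$. Our aim is to show that $\psi=0$ as soon as $\mathcal N$ is non-empty.

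**Definition.** A *box* is a small affinoid $P$ together with $f_1,\dots,f_d\in\mathcal O(P)$ such that the compact set $\{|f_i|\le1\text{ for all }i\}$ of Berkovich points of $P$ lies in $P^\circ$. Its *zeros* are the common zeros of the $f_i$. Its *core* $\Omega$ is the inverse image in $X_C$ of the open subset $\{|f_i|<1\text{ for all }i\}$ of $P^\circ$.

Given a box, put
$$F=P\smallsetminus\bigcup_i\{|f_i|\ge1\},\qquad A=\bigcap_i\{|f_i|\ge1\}.$$
The set $F$ contains $\Omega$. It is closed in $P$, and by the definition of a box its closure in $X_C$ lies in $P$. So it is closed in $X_C$. We write $H^d_F$ for the cohomology of $\mathcal I_1$ with support in $F_\infty$.

Use the Čech complex of the cover of $P\smallsetminus F$ by the $d$ rational subsets $\{|f_i|\ge1\}$. Its last term gives a map
$$\partial:I^+(A)\to H^0(A_\infty,\mathcal I_1)\to H^{d-1}(P_\infty\smallsetminus F_\infty,\mathcal I_1)\to H^d_F.$$
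Each arrow commutes with Frobenius and is almost surjective by (b). Since Frobenius is bijective on $I^+(A)$, we can define
$$\lambda^\flat:I^+(A)\to\mathcal O_{C^\flat},\qquad u\mapsto\big(\lambda\partial(u^{1/p^m})\big)_{m\geq 0}.$$
This map is $\mathcal O_{C^\flat}$-linear and commutes with Frobenius. It extends to a continuous linear form on $I(A)$. By construction,
$$\lambda^\flat=0\iff\lambda\text{ kills the image of }H^d_F\ \Longrightarrow\ \Omega\subset\mathcal N.\tag{2}$$
The last implication holds because $\mathcal I_{1,\Omega}$ is supported in $F_\infty$.

**2.4.1. Lemma.** *If the zeros of a box lie in $\mathcal N$, so does its core.*

*Proof.* For $s\ge0$, let $F_s\subset F$ and $A_s\supset A$ be the sets attached to the box $(P;p^{-s}f_i)$. The constructible sets $\{|f_i|\le|p|^s\text{ for all }i\}$ have the zero set as their intersection. Hence $F_s\subset\mathcal N$ for some $s$. Then $H^d_{F_s}\to H^d(X_\infty,\mathcal I_1)$ factors through the cohomology of $\mathcal I_{1,\mathcal N}$. The maps $\partial$ are compatible with restriction from $A_s$ to $A$, so $\lambda^\flat$ vanishes on the image of $I(A_s)$ in $I(A)$.

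It remains to see that this image is dense. In $A_s$, the set $A$ is defined by $|f_i^{-1}|\le1$. Let $R,S$ be the rings attached to $A_s$ in (b). By the approximation lemma [S1, Corollary 6.7], the tilt of $A_\infty$ is defined by inequalities $|g_i|\le1$ with $g_i\in R^\flat$. The tilted rings for $A$ are thus the Weierstrass localisations $R^\flat\langle g\rangle$ and $S^\flat\langle g\rangle$.

By their universal property, the second is the quotient of the first by the closure of $I(A_s)R^\flat\langle g\rangle$. This closure is therefore $I(A)$. Since $R^\flat$ has dense image in $R^\flat\langle g\rangle$, the image of $I(A_s)$ is dense in $I(A)$. So $\lambda^\flat=0$, and (2) applies. □

**2.4.2. Lemma.** *If $U(\bar K)\subset\mathcal N$, then $\psi=0$.*

*Proof.* Let $x\in X^B$. Choose a small affinoid $P$ with $x\in P^\circ$. We may shrink it so that it lies in an affine chart, and then replace it by a Laurent neighbourhood of $x$ defined by algebraic functions over $\bar K$. So $P$ is defined over a finite extension of $K$.

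Take a Noether normalisation $f:P\to\mathbb D^d$ over that extension. Since $X$ is proper and $f$ is finite, $P^\circ$ is the inverse image of the union of the open unit polydiscs in $\mathbb D^d$ [Bk, §§2.5, 3.1]. Hence there are $c\in\mathbb D^d(\bar K)$ and $\alpha\in\bar K$ with $|f_i(x)-c_i|<|\alpha|<1$ for all $i$.

The image of $P\smallsetminus U_C$ has dimension $<d$. After moving $c$ slightly, we may assume that $c$ is not in this image. Then $(P;(f_i-c_i)/\alpha)$ is a box with zeros in $U(\bar K)$. Its core contains every adic point above $x$. By 2.4.1, $\mathcal N=X_C$. □

## 3. The case of a curve

To spread $\mathcal N$ from a single point, we need boxes with only one zero and a large core. We first construct them on a curve.

Let $Y$ be a smooth connected projective curve over $\bar K$. Every point of $Y^B$ has a basis of connected open neighbourhoods whose complements are non-empty affinoids defined over finite extensions of $K$. This follows from the local structure of curves, together with the fact that a finite union of affinoids other than $Y_C$ is affinoid [FM].

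We also use Runge's theorem [Ra, §3.5]. If such an affinoid has connected complement containing a point $a\in Y(\bar K)$, then the rational functions with no pole outside $a$ are dense in its ring of functions.

**3.1. Lemma.** *Let $Q\subset Y_C$ be an affinoid, and let $W_0\subset Q$ be an open neighbourhood of a point $x\in Y^B$. There is an open neighbourhood $W\subset W_0$ of $x$ with the following property. For distinct $\bar K$-points $a,b$ of $W$, there exist $u,v\in\mathcal O(Q)$ without common zero such that:*

1. *$a$ is the only zero of $u$;*
2. *$|u(b)|<|v(b)|$;*
3. *the compact set $\Sigma=\{|u|\le|v|\}$ lies in $W$.*

*Proof.* Take $W$ from the basis above. Let $D\subset W\smallsetminus\{a\}$ be a closed disc around $b$, small enough that $W\smallsetminus D$ is connected. Apply Runge's theorem to the function equal to $0$ on $Y^B\smallsetminus W$ and to $1/p$ on $D$. We get a rational function $h$ whose only pole is $a$, with $|h|<1$ outside $W$ and $|h(b)|>1$.

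Next we find $u\in\mathcal O(Q)$ whose only zero is $a$. Choose an open disc $D'$ disjoint from $Q$, and a $\bar K$-point $c\in D'$. Let $J$ be the Jacobian of $Y$ and $g$ its dimension. The Abel–Jacobi map $D'^g\to J$ is étale at a general point. So, for a suitable finite extension $K'$ over which $a$ and $c$ are defined, the classes of degree-zero divisors supported in $D'$ contain a neighbourhood of $0$ in $J(K')$. This group is compact, so a positive multiple of $a-c$ lies in that neighbourhood. This gives $u$.

Replace $u$ and $h$ by powers so that $v=uh$ has neither a zero nor a pole at $a$. Then $u,v$ have the required properties. □

**3.2.** Suppose $d=1$ and take $Y=X_{\bar K}$. Apply the lemma with $Q=P$ small and $W_0=P^\circ$. The function $v$ does not vanish on $\Sigma$, so there is $\eta\in|C^\times|$ with $|v|>\eta$ on $\Sigma$. Put $P'=\{|v|\ge\eta\}\subset P$. Then $(P';u/v)$ is a box whose only zero is $a$ and whose core contains $b$.

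By 2.4.1, if one $\bar K$-point of $W$ lies in $\mathcal N$, they all do. The sets $W$ cover the connected space $Y^B$, and two of them that meet share a $\bar K$-point. So if $\mathcal N$ is non-empty, it contains $Y(\bar K)$, and $\psi=0$ by 2.4.2.

## 4. General proof

### 4.1. Unique continuation

**4.1.1. Proposition.** *If $\mathcal N$ is non-empty, then $\psi=0$.*

*Proof.* The set $\mathcal N$ contains a point $a_0\in U(\bar K)$. By 2.4.2 it suffices to show that it contains any other $b_0\in U(\bar K)$. Since $X_{\bar K}$ is normal and connected, Bertini's theorem gives $d-1$ hypersurfaces that cut out a smooth connected curve $Y\subset X_{\bar K}$ through $a_0$ and $b_0$.

Let $x\in Y^B$. Choose a small affinoid $P$ inside a standard affine chart, with $x\in P^\circ$. Then $Q=P\cap Y_C$ is defined by equations $t_1=\dots=t_{d-1}=0$ with $t_i\in\mathcal O(P)$. Apply 3.1 to $Q$ and $W_0=P^\circ\cap Y^B$.

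Given distinct $\bar K$-points $a,b$ of $W$, lift the resulting $u,v$ to $\mathcal O(P)$. Define $\eta$ and $P'=\{|v|\ge\eta\}$ as in 3.2. As $s$ grows, the compact subsets
$$\{|t_i|\le|p|^s\text{ for all } i,\ |u/v|\le1\}$$
of $P'$ decrease to $\Sigma$, which lies in $P'^\circ$. For large $s$, therefore,
$$(P';\ p^{-s}t_1,\dots,p^{-s}t_{d-1},\ u/v)$$
is a box. Its only zero is $a$ and its core contains $b$. By 2.4.1, $a\in\mathcal N$ implies $b\in\mathcal N$. Connectedness of $Y^B$ now gives $Y(\bar K)\subset\mathcal N$, as in 3.2. □

### 4.2. Proof of Theorem 0.7

Since $\varpi$ acts nilpotently on $M\otimes\mathcal O_C$, it is enough to prove almost surjectivity modulo $\varpi$. By 2.3.1 and (a), we may then assume $k=1$ and $M=\mathbb F_p^r$. Let $\psi_1,\dots,\psi_r$ be the coordinates of the quotient map. They are linearly independent over $\mathbb F_p$.

Take a box contained in $B$ with non-empty core, for instance a small polydisc with its coordinates divided by $p$. The construction of 2.4 gives a map
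$$(\lambda_1^\flat,\dots,\lambda_r^\flat):I^+(A)\to\mathcal O_{C^\flat}^r.$$
Its image $E$ is an $\mathcal O_{C^\flat}$-submodule on which Frobenius is bijective.

The span of $E$ over $C^\flat$ is defined over $\mathbb F_p$, since its reduced echelon basis is fixed by Frobenius. Suppose that it is a proper subspace. Then some non-zero $\mathbb F_p$-linear combination $\psi$ of the $\psi_i$ has $\lambda^\flat=0$. By (2) the core of the box is null for $\psi$, contradicting 4.1.1.

So $E\supset t\,\mathcal O_{C^\flat}^r$ for some $t\neq0$. Applying the inverse of Frobenius gives $E\supset t^{1/p^m}\mathcal O_{C^\flat}^r$ for every $m$. Hence $H^d_F\to(\mathcal O_C/\varpi)^r$ is almost surjective. Since $F\subset B$, this map factors through $H^d(X_\infty,\mathcal I_{1,B})$. □

### 4.3. The classes killed by an element that avoids the lowest weight

Let $\mathbb L\neq0$ have lowest weight $w$. Let $y=(y_n)\in\mathbb H(\mathbb L)$ satisfy
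$$y_n\in\mathrm{Fil}^{w+1}T_n(\mathbb L)\quad\text{for all }n.\tag{3}$$
By Poincaré duality, $y$ defines compatible linear forms $\tilde H^d_c(\mathbb L^\vee/p^k)\to\mathbb Z/p^k$.

Let $\tilde\phi$ be as in 2.1.1, defined on an affinoid $B\subset U_{K'}$. Fix a generator of $\mathbb Z_p(1)$. Then $\tilde\phi$ gives compatible sections of the étale sheaves $\mathbb L^\vee\otimes\mathcal O^+/p^k$ on $B_C$, on which $G_{K'}$ acts by $\chi^{-w}$. Multiplication by $\tilde\phi$, followed by (c) and by $y$, gives an almost morphism
$$H^d(X_\infty,\mathcal I_{k,B})\to\tilde H^d_c(\mathbb L^\vee/p^k)\otimes\mathcal O_C\to\mathcal O_C/p^k.\tag{4}$$

**4.3.1. Lemma.** *The morphism* (4) *is almost zero.*

*Proof.* For $K''/K'$ finite, let $\mathcal O^+_{n,K''}$ be the sheaf on $|X_{n,K''}|$ obtained by extending $\mathcal O^+$ by zero from the inverse image of $B$. The tower is étale over $B$. By the Ax–Sen–Tate theorem, the completed residue field at a point of $B_\infty$ is the completion of the union of the residue fields of its images at the levels $(n,K'')$. Hence the direct limit of the pull-backs of the $\mathcal O^+_{n,K''}$ maps onto $\mathcal I_{k,B}$, as one checks on stalks.

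By (a), and since $|X_\infty|=\varprojlim|X_{n,K''}|$, every class in the source of (4) comes from some
$$c\in H^d(|X_{n,K''}|,\mathcal O^+_{n,K''}).$$
The products $c\,\tilde\phi$ modulo all powers of $p$ are compatible. By (c) they define a vector
$$\xi\in H^d_c(U_{n,\bar K},\mathbb L^\vee)\otimes C$$
on which $G_{K''}$ acts by $\chi^{-w}$. The value of (4) on our class is the reduction of $\langle y_n,\xi\rangle$.

Put $V'=\mathbb Q_p\otimes\mathrm{Fil}^{w+1}T_n(\mathbb L)$. Pairing with $\xi$ gives a $G_{K''}$-equivariant map $V'\to C(w)$. It is zero by Tate's theorem, since $w$ is not a weight of $V'$. By (3), $\langle y_n,\xi\rangle=0$. □

### 4.4. Removing the lowest weight

**4.4.1. Proposition.** *If $y$ satisfies* (3)*, then $y\in\mathbb H(\mathrm{Fil}^{w+1}\mathbb L)$.*

*Proof.* Put $\mathbb L'=\mathrm{Fil}^{w+1}\mathbb L$ and $\mathbb L''=\mathbb L/\mathbb L'$. Let $T'\subset T$ be the stalks of $\mathbb L'\subset\mathbb L$ at $x_0$.

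At any point $x\in U(\bar K)$, the module $\mathrm{Fil}^{w+1}\mathbb L_x$ is the common kernel of the forms $\phi$ of 2.1.1. By (1), and since $T$ has finite rank, there are finitely many points $x_i$, paths $\gamma_i$ and forms $\phi_i$ such that the maps
$$\ell_i=\phi_i\circ\gamma_i:T\to\mathcal O_C$$
have common kernel $T'$. We scale the $\phi_i$ so that the extensions $\tilde\phi_i$ exist. All norms on $\mathbb Q_p\otimes T/T'$ are equivalent, so there is an integer $k_0$ such that, for all $k\ge k_0$ and $v\in T$,
$$\ell_i(v)\in p^k\mathcal O_C\text{ for all }i\ \Longrightarrow\ v\in T'+p^{k-k_0}T.\tag{5}$$

Fix $k\ge k_0$. Let $\rho:U'\to U_{\bar K}$ be a connected finite étale cover trivialising $\mathbb L/p^k$. It is defined over a finite extension of $K$. Choose a point above $x_0$; this identifies $\rho^*\mathbb L/p^k$ with the constant sheaf $T/p^k$. The tower pulled back to $U'$ is perfectoid by 2.2. The pull-back $y'$ of $y$ is compatible with traces and satisfies (3). Modulo $p^k$, it is a homomorphism
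$$\psi:\varinjlim_n H^d_c(U'\times_UU_n,\mathbb Z/p^k)\to T/p^k.$$
Let $M$ be the image of $\psi$.

Let $x_i'$ be the end point of the lift of $\gamma_i$ to $U'$. The stalk of $\mathcal O^+/p^k$ at this $C$-point is $\mathcal O_C/p^k$. So on a sufficiently small polydisc $B_i$ around $x_i'$, the section $\tilde\phi_i$ modulo $p^k$ equals the constant section $\ell_i$.

By 4.3.1, applied on $U'$, the form $\ell_i\circ(\psi\otimes\mathcal O_C)$ almost kills the classes supported above $B_i$. By Theorem 0.7, $\psi\otimes\mathcal O_C$ maps these classes almost onto $M\otimes\mathcal O_C$. Hence $\ell_i(M)$ is almost zero in $\mathcal O_C/p^k$, and so it is zero.

This holds for every $i$. By (5), $M$ maps to zero in $T/(T'+p^{k-k_0}T)$. In other words, $y$ has image zero in $\mathbb H(\rho_*\rho^*\mathbb L''/p^{k-k_0})$. Since $\mathbb H$ is left exact, it has image zero in $\mathbb H(\mathbb L''/p^{k-k_0})$. The integer $k_0$ does not depend on $k$, so $y$ has image zero in $\mathbb H(\mathbb L'')$. By left exactness again, $y\in\mathbb H(\mathbb L')$. □

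### 4.5. Proof of Theorem 0.3

The inclusion $\mathbb H(\mathrm{Fil}^j\mathbb L)\subset\varprojlim\mathrm{Fil}^jT_n(\mathbb L)$ follows from 2.1 and 2.3.1. We prove the converse by induction on the rank of $\mathbb L$. There is nothing to prove if $\mathbb L=0$, or if the lowest weight $w$ is $\ge j$.

Otherwise, let $y\in\varprojlim\mathrm{Fil}^jT_n(\mathbb L)$. It satisfies (3). By 4.4.1 it lies in $\mathbb H(\mathbb L')$, where $\mathbb L'=\mathrm{Fil}^{w+1}\mathbb L$ has smaller rank.

By semisimplicity, $\mathbb Q_p\otimes\mathbb L'$ is a direct summand of $\mathbb Q_p\otimes\mathbb L$ on $U_{\bar K}$. So the Galois-equivariant map $T_n(\mathbb L')\to T_n(\mathbb L)$ has torsion kernel, and therefore $y\in\varprojlim\mathrm{Fil}^jT_n(\mathbb L')$. The local system $\mathbb L'$ is de Rham and geometrically semisimple, and $\mathrm{Fil}^j\mathbb L'=\mathrm{Fil}^j\mathbb L$. The induction hypothesis gives $y\in\mathbb H(\mathrm{Fil}^j\mathbb L)$. □

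## References

[Be] L. Berger, *Représentations de de Rham et normes universelles*, Bull. Soc. Math. France 133 (2005).

[Bk] V. Berkovich, *Spectral theory and analytic geometry over non-Archimedean fields*, Amer. Math. Soc., 1990.

[BS] B. Bhatt, P. Scholze, *Prisms and prismatic cohomology*, Ann. of Math. 196 (2022).

[CG] J. Coates, R. Greenberg, *Kummer theory for abelian varieties over local fields*, Invent. Math. 124 (1996).

[DLLZ] H. Diao, K.-W. Lan, R. Liu, X. Zhu, *Logarithmic Riemann–Hilbert correspondences for rigid varieties*, J. Amer. Math. Soc. 36 (2023).

[FM] J. Fresnel, M. Matignon, *Sur les espaces analytiques quasi-compacts de dimension 1 sur un corps valué complet ultramétrique*, Ann. Mat. Pura Appl. 145 (1986).

[HJ] D. Hansen, C. Johansson, *Perfectoid Shimura varieties and the Calegari–Emerton conjectures*, arXiv:2011.03951.

[LZ] R. Liu, X. Zhu, *Rigidity and a Riemann–Hilbert correspondence for p-adic local systems*, Invent. Math. 207 (2017).

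[Ma] B. Mazur, *Rational points of abelian varieties with values in towers of number fields*, Invent. Math. 18 (1972).

[PR] B. Perrin-Riou, *Représentations p-adiques et normes universelles I. Le cas cristallin*, J. Amer. Math. Soc. 13 (2000).

[P1] G. Ponsinet, *Universal norms and the Fargues–Fontaine curve*, arXiv:2010.02292.

[P2] G. Ponsinet, *Bloch–Kato groups over perfectoid fields and Galois theory of p-adic periods*, arXiv:2412.00227.

[Ra] M. Raynaud, *Revêtements de la droite affine en caractéristique p > 0 et conjecture d'Abhyankar*, Invent. Math. 116 (1994).

[Sd] C. Scheiderer, *Quasi-augmented simplicial spaces, with an application to cohomological dimension*, J. Pure Appl. Algebra 81 (1992).

[S1] P. Scholze, *Perfectoid spaces*, Publ. Math. IHÉS 116 (2012).

[S2] P. Scholze, *p-adic Hodge theory for rigid-analytic varieties*, Forum Math. Pi 1 (2013), and corrigendum.

[S3] P. Scholze, *Perfectoid spaces: a survey*, Current Developments in Mathematics 2012.

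[S4] P. Scholze, *On torsion in the cohomology of locally symmetric varieties*, Ann. of Math. 182 (2015).
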